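\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,latexsym,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\tr}{\mathrm{tr}}
\newcommand{\mt}{\mathrm{mt}}
\newcommand{\Span}{\mathrm{span}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\bproof}{\noindent{\bf Proof: }}
\newcommand{\eproof}{\hfill $\Box$\medskip}
\newcommand{\bremark}{\noindent{\bf Remark: }}
\newcommand{\eremark}{\medskip}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cF}{{\cal F}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
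\newcommand{\bN}{{\mathbb N}}
\newcommand{\bR}{{\mathbb R}}

\begin{document}
\title{A non-Hilbertian Banach space with all the extension properties
$M_p$ and a characterization of the spaces with $M_p$ for some $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Banach space $Z$ of type 2, not isomorphic to a Hilbert
space, such that every bounded operator from any subspace of $Z$ into an
$L_p$-space, $1\le p\le\infty$, extends to $Z$. The same holds for
operators into $C(K)$-spaces, UMD spaces and 2-uniformly smooth spaces.
Thus extension of operators into the classical spaces does not
characterize Hilbert spaces, although Casazza and Nielsen showed that a
single target $\ell_p$, $2<p<\infty$, does so among K\"othe function
spaces on $[0,1]$.

We also determine all Banach spaces $X$ with the extension property for
some $\ell_p$, $2<p<\infty$. They are the spaces for which the
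$\ell_2$-norm of the approximation numbers of $u\colon\ell_2^N\to X$ is
dominated by $\pi_2(u^*)$. Such a space is a weak Hilbert space, and it is
isomorphic to a Hilbert space if its dual has the same property.
\end{abstract}

\section*{Introduction}

Let us say that a Banach space $X$ has the {\em $Y$-extension property} if
every bounded operator from a subspace of $X$ to $Y$ has a bounded
extension from $X$ to $Y$. By the complemented subspace theorem of
Lindenstrauss and Tzafriri \cite{LT}, only the isomorphs of Hilbert spaces
have this property for all $Y$. By Maurey's theorem \cite{M}, all spaces
of type 2 have it when $Y$ is of cotype 2. One would like to know which
targets are needed to force a Hilbert space structure, and in particular
whether the classical spaces suffice.

Casazza and Nielsen \cite{CN} studied the $\ell_p$-extension property,
which they called $M_p$. For $2<p<\infty$, where Maurey's theorem no
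longer applies, they found it to be very restrictive. A K\"othe function
space on $[0,1]$ with such an $M_p$ is isomorphic to $L_2$, and a Banach
lattice of type 2 with $M_p$ is isomorphic to a Hilbert space. For a
general Banach lattice they showed that $M_p$ makes it a weak Hilbert
space, and for a general Banach space they obtained weak type 2 and lower
2-estimates for unconditional sequences. Extension into $\ell_p$ has since
turned out to govern the embeddings of free $p$-convex Banach lattices
\cite{OTTT}; see also \cite{CFM} for the related case $Y=X$. We know of no
earlier example of a non-Hilbertian space with $M_p$ for even one $p$,
$2<p<\infty$.

Our main result, Theorem \ref{main}, provides a space $Z$ of type 2, not
isomorphic to a Hilbert space, which has $M_p$ for all $1\le p\le\infty$.
It has the $Y$-extension property whenever $Y$ is of cotype 2, is
2-uniformly smooth, is a UMD space or is a $C(K)$-space. This includes all
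$L_p$-spaces and the Schatten classes $S_p$, $1\le p<\infty$. The main
reason is that every operator of martingale type 2 defined on a subspace
of $Z$ extends to $Z$ through a Hilbert space.

Our second result, Theorem \ref{char}, identifies the spaces in question
without any lattice assumption. A Banach space $X$ has $M_p$ for some $p$,
$2<p<\infty$, if and only if there is a constant $C$ so that
\[
\Big(\sum_n a_n(u)^2\Big)^{1/2}\le C\pi_2(u^*)\quad
\mbox{for all $N$ and all $u\colon\ell_2^N\to X$},
\]
and it then has $M_p$ for all even integers $p$. Such a space is a weak
Hilbert space. Moreover, $X$ is isomorphic to a Hilbert space as soon as
both $X$ and $X^*$ are of this kind. We do not know whether the inequality
implies $M_p$ for the remaining $p>2$, and we do not settle the question
from \cite{CN} whether $M_1$ implies the Maurey extension property.

The definition of $Z$ combines familiar ingredients: functionals carried by
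the segments of a tree, as in James' space \cite{J}; repeated averages
over a hierarchy of intervals, as in the theory of Tsirelson and Schreier
spaces \cite{AMT}; and $K$-functionals, which Pisier and Xu \cite{PX} used
to produce spaces of type 2 with bad martingale behaviour.

The paper is organized as follows. Section 1 contains a criterion for
extension through a Hilbert space and two estimates for sums of operators
of rapidly increasing ranks. In Section 2 we construct $Z$ and prove the
main result. Section 3 contains the characterization.

\setcounter{section}{-1}
\section{Notation and Preliminaries}

All spaces are real and all operators are bounded and linear. Unexplained
terminology is that of \cite{DJT} and \cite{P3}, and for UMD spaces we
refer to \cite{HNVW}. Hilbert space norms are written $|\cdot|$ and the
Hilbert--Schmidt norm is written $\|\cdot\|_{\HS}$. The norm of
factorization through a Hilbert space is $\gamma_2$.

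Let $u\colon\ell_2^N\to X$. We put $\ell(u)=(\bE\|ug\|^2)^{1/2}$, where
$g$ is a standard Gaussian vector. The approximation number $a_n(u)$ is
the distance from $u$ to the operators of rank less than $n$. It equals
the least norm of a restriction of $u$ to a subspace of codimension less
than $n$.

By a {\em quadratic form} we mean the square of a Hilbertian seminorm. The
quadratic forms $q$ on $X$ with $q(x)\le\|x\|^2$ for all $x$ form a convex
set $\cQ(X)$, which is compact for pointwise convergence. The definition
of the 2-summing norm gives, for any orthonormal basis $(e_i)$,
\begin{equation}\label{dual}
\pi_2(u^*)^2=\max_{q\in\cQ(X)}\sum_i q(ue_i)\le\sum_i\|ue_i\|^2 .
\end{equation}
If $u$ takes values in a subspace of $X$, then $\pi_2(u^*)$ is always
computed with $u$ regarded as an operator into $X$.

A finite family $(h_i)$ of nonzero vectors in $\ell_2^N$ is called a {\em
Bessel family} if $\sum_i\la h_i,h\ra^2\le|h|^2$ for all $h$. Thus
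$\pi_2(u)^2$ is the supremum of $\sum\|uh_i\|^2$ over all Bessel families.
A random vector $\xi$ is {\em subisotropic} if $\bE\la\xi,h\ra^2\le|h|^2$
for all $h$; in that case $\bE\|u\xi\|^2\le\pi_2(u)^2$. Given a Bessel
family and weights $p_i>0$ with $\sum p_i\le1$, the {\em associated random
vector} $\xi$ equals $h_i/\sqrt{p_i}$ with probability $p_i$ and $0$ with
the remaining probability. It is subisotropic, and
$\bE\|u\xi\|^2=\sum\|uh_i\|^2$ for every $u$.

An operator $T\colon E\to Y$ is of {\em martingale type 2} if there is a
constant $C$ so that
\[
\bE\Big\|\sum_kT\Delta_k\Big\|^2\le C^2\sum_k\bE\|\Delta_k\|^2
\]
for all $E$-valued martingale difference sequences $(\Delta_k)$ on finite
probability spaces. The least such $C$ is denoted by $\mt(T)$, and
$\|T\|\le\mt(T)$. The identity of a 2-uniformly smooth space is of
martingale type 2 \cite{P1}.

The following facts on weak Hilbert spaces are needed only in Section 3.
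The first two can be found in \cite{P2} and \cite[Chapters 10--15]{P3},
and the third is a theorem of Johnson and Pisier \cite{JP}.
\begin{itemize}
\item[(W1)] Let $D_n(X)$ be the supremum of $|\det(f_i(x_j))_{i,j\le n}|$
over $x_j\in B_X$ and $f_i\in B_{X^*}$. Then $X$ is a weak Hilbert space
if and only if $\sup_nD_n(X)^{1/n}<\infty$.
\item[(W2)] If $X$ is a weak Hilbert space, then $X$ and $X^*$ are of weak
cotype 2 and $X$ is K-convex. Explicitly, there is a constant $W$ so that
$a_n(v)\le W\ell(v)/\sqrt n$ for every $v$ from $\ell_2^N$ to $X$ or to
$X^*$, and so that for every $u\colon\ell_2^N\to X$ there is a
$w\colon\ell_2^N\to X^*$ with $\ell(w)\le1$ and $\ell(u)\le W\tr(u^*w)$.
\item[(W3)] If $X$ is a weak Hilbert space, there is an integer $K$ so
that for every finite dimensional $V\subseteq X$ some operator $S$ on $X$
is the identity on $V$, has norm at most $K$ and has rank at most
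$K\dim V$.
\end{itemize}

\section{Some basic results on extension through a Hilbert space}

The first lemma is the separation argument behind Maurey's theorem
\cite{M}.

\begin{lemma}\label{criterion}
Let $E$ be a subspace of $X$ and let $T\colon E\to Y$ satisfy
$\pi_2(Tu)\le C\pi_2(u^*)$ for all $N$ and all $u\colon\ell_2^N\to E$.
Then $T$ has an extension $\widetilde T\colon X\to Y$ with
$\gamma_2(\widetilde T)\le C$.
\end{lemma}

\bproof
As $(x_i)$ runs through the finite families in $E$, the functions
$q\mapsto C^2\sum q(x_i)-\sum\|Tx_i\|^2$ form a convex cone of continuous
affine functions on $\cQ(X)$. By \eqref{dual} each of them has a
nonnegative maximum. By Ky Fan's minimax lemma they are all nonnegative
at a common point $q$, so $\|Tx\|^2\le C^2q(x)$ for $x\in E$. To obtain
$\widetilde T$, map $X$ into the Hilbert space defined by $q$, project
orthogonally onto the closure of the image of $E$, and apply the operator
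induced by $T$.
\eproof

We now fix two sequences of integers, to be used in this section and the
next. Put $n_{-1}=n_0=1$, $d_0=1$, and
\begin{equation}\label{growth}
d_k=16^kn_{k-1},\qquad n_k=(3d_k)^{d_k}n_{k-1}\qquad\mbox{for $k\ge1$}.
\end{equation}
Then $d_k/d_{k-1}$ is an integer and $d_k/d_{k-1}\ge16^k$.

The next lemma rests on the observation that any subisotropic vector, cut
into blocks of rapidly increasing dimensions, is close to a sum of two
martingales.

\begin{lemma}\label{martingale}
Let $P_1,P_2,\dots$ be mutually orthogonal projections on $\ell_2^N$ whose
sum is the identity, and let $u\colon\ell_2^N\to E$. Assume that
\begin{equation}\label{blocks}
{\rm rank}\,P_k\le d_k\quad\mbox{and}\quad
\|uP_k\|\le(k+3)d_{k-1}^{-1/2}\quad\mbox{for all $k\ge 1$}.
\end{equation}
Then every $T\colon E\to Y$ of martingale type 2 satisfies
\[
\pi_2(Tu)\le\mt(T)\Big(\sqrt2\Big(\sum_k\pi_2(uP_k)^2\Big)^{1/2}+18\Big).
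\]
\end{lemma}

\bproof
Let $(h_i)$ be a Bessel family and put $p_i=\sum_kd_k^{-2}|P_kh_i|^2$.
Then $\sum p_i\le\sum_{k\ge1} d_k^{-1}<1$, and the associated random
vector $\xi$ satisfies $|P_k\xi|\le d_k$. We have to estimate
$\bE\|Tu\xi\|^2$.

By the usual volume estimate, the ball of radius $d_k$ in the range of
$P_k$ can be split into at most $(3d_k)^{d_k}$ cells of diameter at most
2. Let $\cF_k$ be the algebra which records the cells containing
$P_1\xi,\dots,P_k\xi$, and let $\cF_0$ and $\cF_{-1}$ be trivial. Then
$\cF_k$ has at most $n_k$ atoms. Put
\[
\eta_k=\bE(P_k\xi\mid\cF_k),\qquad\zeta_k=\bE(P_k\xi\mid\cF_{k-2}),
\qquad\Delta_k=u(\eta_k-\zeta_k).
\]
We have $|P_k\xi-\eta_k|\le2$. Since $\xi$ is subisotropic,
$|\bE(\xi1_A)|^2\le\bP(A)$ for every event $A$. Summing over the atoms of
$\cF_{k-2}$ gives $\bE|\zeta_k|^2\le n_{k-2}$. Hence by \eqref{growth} and
\eqref{blocks}
\begin{equation}\label{error}
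\Big(\bE\Big\|u\xi-\sum_k\Delta_k\Big\|^2\Big)^{1/2}
\le\sum_k\|uP_k\|\big(2+n_{k-2}^{1/2}\big)
\le3\sum_{k\ge1}(k+3)4^{1-k}\le18 .
\end{equation}
The difference of the two conditional expectations is an orthogonal
projection on scalar $L_2$. Therefore $\eta_k-\zeta_k$ is subisotropic,
and $\bE\|\Delta_k\|^2\le\pi_2(uP_k)^2$. Both $(\Delta_{2k})$ and
$(\Delta_{2k-1})$ are martingale difference sequences. Applying the
martingale type inequality to each and using \eqref{error} finishes the
proof.
\eproof

For operators into $L_p$ with $p$ even, polynomial growth of the ranks is
enough. This will be used in Section 3.

\begin{lemma}\label{even}
Let $p$ be an even integer and let $w_1,\dots,w_m\colon\ell_2^N\to
L_p(\mu)$. Let $r_j$ be the dimension of the span of the ranges of
$w_1,\dots,w_{j-1}$, with $r_1=0$. Then
\[
\pi_2\Big(\sum_jw_j\Big)\le\Big((p-1)\sum_j\pi_2(w_j)^2\Big)^{1/2}
+2\sum_jr_j^{(p-1)/2}\|w_j\| .
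\]
\end{lemma}

\bproof
The duality map of $L_p$ is $\cJ f=\|f\|^{2-p}f^{p-1}$, and the
2-smoothness of $L_p$ gives
\[
\|f+h\|^2\le\|f\|^2+2\la\cJ f,h\ra+(p-1)\|h\|^2 .
\]
Let $\xi$ be subisotropic, and put $f_j=\sum_{i\le j}w_i\xi$ and
$s_j=(\bE\|f_j\|^2)^{1/2}$. Expanding the power shows that $\cJ f_{j-1}$
stays in a fixed space of dimension at most $r_j^{p-1}$. Thus
$w_j^*\cJ f_{j-1}$ stays in the range of a fixed orthogonal projection $Q$
of at most that rank, and
\[
\bE\la\cJ f_{j-1},w_j\xi\ra=\bE\la w_j^*\cJ f_{j-1},Q\xi\ra
\le\|w_j\|s_{j-1}r_j^{(p-1)/2}.
\]
Summing over $j$, we find that $s=\max s_j$ satisfies
\[
s^2\le2s\sum_jr_j^{(p-1)/2}\|w_j\|+(p-1)\sum_j\pi_2(w_j)^2,
\]
and the lemma follows.
\eproof

\section{The main result}

This section is devoted to the following theorem.

\begin{theorem}\label{main}
There is a Banach space $Z$, an $\ell_2$-sum of finite dimensional spaces,
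with the following properties:
\begin{itemize}
\item[(i)] $Z$ is of type 2 and is not isomorphic to a Hilbert space.
\item[(ii)] Every operator $T$ of martingale type 2 from a subspace of $Z$
to a Banach space $Y$ has an extension $\widetilde T\colon Z\to Y$ with
$\gamma_2(\widetilde T)\le26\,\mt(T)$.
\item[(iii)] If $Y$ is of cotype 2, is 2-uniformly smooth or is a UMD
space, then every operator from a subspace of $Z$ to $Y$ extends to an
operator on $Z$ which factors through a Hilbert space.
\item[(iv)] $Z$ has the $C(K)$-extension property for every compact
Hausdorff space $K$.
\end{itemize}
In particular $Z$ has the $L_p(\mu)$-extension property for all
$1\le p\le\infty$ and all measures $\mu$.
\end{theorem}

We first define a hierarchy of intervals of $\bN=\{1,2,\dots\}$. For
$a\ge1$ and $m\ge0$, the interval $I(a,m)$ has minimum $a$ and {\em
height} $m$. Put $I(a,0)=\{a\}$. For $m\ge1$ let $I=I(a,m)$ be the union
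of
\[
\tau_I=2^{a+m}d_a^8
\]
consecutive intervals $I(a_i,m-1)$, where $a_1=a$ and
$a_{i+1}=1+\max I(a_i,m-1)$. These intervals are the {\em children} of
$I$.

Write $\bN$ as a union of consecutive intervals $\Lambda_m=I(b_m,m)$,
$m\ge1$, and note that $b_m\ge m$. Let $\cI$ consist of the $\Lambda_m$
and all their descendants, and let $\cI_+$ be the members of $\cI$ of
positive height. For each $j\le m$ the members of height $j$ inside
$\Lambda_m$ partition $\Lambda_m$. With $R_I=d_{\min I}^8$ we have
\begin{equation}\label{sum}
\sum_{I\in\cI_+}\frac{R_I}{\tau_I}\le\sum_{a,m\ge1}2^{-a-m}=1 .
\end{equation}
Define a probability $\lambda_I$ on each $I\in\cI$ by
$\lambda_{\{t\}}(t)=1$ and $\lambda_I(t)=\lambda_J(t)/\tau_I$, where $J$
is the child of $I$ containing $t$.

Next we define a tree. Its {\em nodes of level $t$} are the intervals
$[(i-1)/d_t,i/d_t)$, $1\le i\le d_t$. Let $H_t$ be the Euclidean space
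with an orthonormal basis $(e_s)$ indexed by the nodes $s$ of level $t$,
and let $H=(\sum_{t\ge1}H_t)_2$. We put $H_I=\sum_{t\in I}H_t$ and write
$x_t$ and $x_I$ for the orthogonal projections of $x\in H$ onto $H_t$ and
$H_I$. For $\w\in[0,1)$ let $e_t(\w)$ be the basis vector of the node of
level $t$ containing $\w$, and put
\[
v_I(\w)=\sum_{t\in I}\lambda_I(t)^{1/2}e_t(\w),\qquad
V_I(x)=\max_\w|\la x,v_I(\w)\ra| .
\]
The $v_I(\w)$ are unit vectors, and for $I\in\cI_+$
\begin{equation}\label{children}
v_I(\w)=\tau_I^{-1/2}\sum_{J\ {\rm child\ of}\ I}v_J(\w).
\end{equation}

\begin{definition}
For $x\in H$ and $I\in\cI$ put $\|x\|_I=|x_I|$ if $I$ is a singleton, and
\[
\|x\|_I^2=\min\{|x_I-y|^2+R_IV_I(y)^2\mid y\in H_I\}\quad
\mbox{if $I\in\cI_+$}.
\]
The space $Z$ consists of those $x\in H$ for which
\[
\|x\|^2=\sum_{I\in\cI}\|x\|_I^2=|x|^2+\sum_{I\in\cI_+}\|x\|_I^2<\infty .
\]
\end{definition}

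Each $\|\cdot\|_I$ is a seminorm with $\|x\|_I\le|x_I|$. Hence $Z$ is the
$\ell_2$-sum of the finite dimensional spaces
$Z_m=(H_{\Lambda_m},\|\cdot\|)$, and $\|x\|^2\le(m+1)|x|^2$ on $Z_m$.

\begin{proposition}\label{nothilbert}
The identity of $Z$ is not of martingale type 2. In particular $Z$ is not
isomorphic to a Hilbert space.
\end{proposition}

\bproof
Let $I\in\cI_+$, $y\in H_I$ and $b=\la y,v_I(\w)\ra$. Then
\[
|v_I(\w)-y|^2+R_IV_I(y)^2\ge(1-b)^2+b^2\ge\tfrac12,
\]
so $\|v_I(\w)\|_I^2\ge\frac12$. Fix $m$ and write $v=v_{\Lambda_m}$ and
$\lambda=\lambda_{\Lambda_m}$. For $I\subseteq\Lambda_m$ we have
$v(\w)_I=\lambda(I)^{1/2}v_I(\w)$. Summing over the $m$ positive heights
gives $\|v(\w)\|^2\ge m/2$.

On the other hand, if the node $s$ has level $t\in I\in\cI_+$, then the
choice $y=e_s$ gives $\|e_s\|_I^2\le R_I\lambda_I(t)\le R_I/\tau_I$. By
\eqref{sum}, $\|e_s\|^2\le2$.

Equip $[0,1)$ with Lebesgue measure and let $\bar e_t$ be the conditional
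expectation of the function $e_t$ given the node of level $t-1$. Each
value of $\bar e_t$ is an average of $d_t/d_{t-1}$ basis vectors of $H_t$,
so $|\bar e_t|^2\le16^{-t}$. The functions
$\Delta_t=\lambda(t)^{1/2}(e_t-\bar e_t)$, $t\in\Lambda_m$, are martingale
differences, and pointwise
\[
\sum_t\|\Delta_t\|^2\le8,\qquad
\Big\|v-\sum_t\Delta_t\Big\|^2\le(m+1)16^{-m}\le1 .
\]
Thus $\|\sum\Delta_t\|\ge\sqrt{m/2}-1$, and $m$ is arbitrary.
\eproof

The remaining properties of $Z$ depend on two lemmas. The first says that
after removing a part controlled by $\|\cdot\|_J$, a Hilbert--Schmidt
operator is almost orthogonal to every $v_J(\w)$.

\begin{lemma}\label{removal}
Let $J\in\cI$ and let $w\colon\ell_2^N\to H_J$ satisfy $\|w\|_{\HS}\le1$.
There is a self-adjoint contraction $L$ on $H_J$ so that
\[
|x-Lx|\le\|x\|_J\quad\mbox{for all $x\in H_J$},\qquad
|w^*Lv_J(\w)|\le d_{\min J}^{-4}\quad\mbox{for all $\w$}.
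\]
If $J$ is a singleton, we may take $L=0$.
\end{lemma}

\bproof
The last assertion is clear, so let $J\in\cI_+$. In the convex hull of the
finitely many operators $R_J\,v_J(\w)\otimes v_J(\w)$ choose $A$ which
minimizes $\tr(w^*(1+A)^{-1}w)$, and put $L=(1+A)^{-1}$.

We have $\la Ay,y\ra\le R_JV_J(y)^2$ for all $y$, and $y=Lx$ minimizes
$|x-y|^2+\la Ay,y\ra$. This gives $|x-Lx|\le\|x\|_J$. Differentiating at
$A$ along the segment towards $A'=R_J\,v_J(\w)\otimes v_J(\w)$ gives
$\tr(w^*L(A'-A)Lw)\le0$. Since $0\le LAL\le1$, it follows that
\[
R_J|w^*Lv_J(\w)|^2\le\tr(w^*LALw)\le1 .
\]
\eproof

The second lemma is where the tree structure is used. Its estimate does
not depend on the number of branches.

\begin{lemma}\label{gauss}
Let $J\in\cI$ and $0<\eta\le1$. Let $G$ be a centered Gaussian vector in
$H_J$ with $\bE|G|^2\le1$ and $\bE\la G,v_J(\w)\ra^2\le\eta^8$ for all
$\w$. Then $(\bE V_J(G)^2)^{1/2}\le6\eta$.
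\end{lemma}

\bproof
Write $v=v_J$. For a node $s$ of level $t\in J$ put $G_s=\la G,e_s\ra$ and
$\nu(s)=\lambda_J(t)$. We regard $\nu$ as a measure on these nodes; the
nodes containing a given $\w$ have total measure 1. Call $s$ {\em heavy}
if $\bE G_s^2>\eta^4\nu(s)$ and {\em light} otherwise. The heavy nodes
have total measure at most $\eta^{-4}$. Let $Q$ be the coordinate
projection onto them, and put
\[
\Phi=\Big(\sum_{s\ {\rm light}}G_s^4/\nu(s)\Big)^{1/4}.
\]
Then $\bE\Phi^4\le3\eta^4\sum\bE G_s^2\le3\eta^4$. By H\"older's
inequality, for every $\w$,
\begin{equation}\label{light}
|\la G,(1-Q)v(\w)\ra|\le\sum_{s\ni\w,\ s\ {\rm light}}
\nu(s)\frac{|G_s|}{\nu(s)^{1/2}}\le\Phi .
\end{equation}

Let $B(\w)$ be the chain of heavy nodes containing $\w$, so that
\[
|Qv(\w)-Qv(\w')|^2=\nu(B(\w)\triangle B(\w')).
\]
Choose a maximal family $\w_1,\dots,\w_n$ for which the vectors $Qv(\w_i)$
have mutual distances greater than $\eta$. Put $B_i=B(\w_i)$ and order the
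family so that $\nu(B_i)$ is nondecreasing. For $l<i$ we then have
$\nu(B_i\setminus B_l)\ge\eta^2/2$. The sets $B_i\cap B_l$, $l<i$, are
initial segments of the chain $B_i$, so one of them contains all the
others. Therefore $\nu(B_i\setminus\bigcup_{l<i}B_l)\ge\eta^2/2$ for
$i\ge2$, and $n\le1+2\eta^{-6}\le3\eta^{-6}$.

By maximality and \eqref{light},
\[
V_J(G)\le\max_{i\le n}|\la G,v(\w_i)\ra|+\eta|G|+2\Phi .
\]
The $L_2$-norm of the right hand side is at most
$(n\eta^8)^{1/2}+\eta+2\cdot3^{1/4}\eta\le6\eta$.
\eproof

We can now prove the central estimate.

\begin{proposition}\label{key}
Let $u\colon\ell_2^N\to Z$ satisfy $\pi_2(u^*)\le1$. Then
$\ell(u)\le\sqrt3$. Further, there are mutually orthogonal projections
$P_k$ with sum the identity so that \eqref{blocks} holds and
$(\sum_k\pi_2(uP_k)^2)^{1/2}\le5$.
\end{proposition}

\bproof
Since $|\cdot|^2\in\cQ(Z)$, the Hilbert--Schmidt norm of
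$u\colon\ell_2^N\to H$ is at most 1. For each $J\in\cI$ let $L_J$ be given
by Lemma \ref{removal} for the operator $h\mapsto(uh)_J$, with $L_J=0$ for
singletons. Define
\[
q(x)=\sum_{J\in\cI}|x_J-L_Jx_J|^2,\qquad
U_I(x)=\sum_{J\ {\rm child\ of}\ I}V_J(L_Jx_J)\quad(I\in\cI_+).
\]
Then $q$ is a quadratic form and $|x|^2\le q(x)\le\|x\|^2$. By
\eqref{dual} the form $q\circ u$ on $\ell_2^N$ has trace at most 1.

In the definition of $\|x\|_I$ take $y=\sum L_Jx_J$, the sum being over
the children of $I$. By \eqref{children}, $V_I(y)\le\tau_I^{-1/2}U_I(x)$.
As each $J$ is a child of at most one $I$, we obtain
\begin{equation}\label{upper}
\|x\|^2\le2q(x)+\sum_{I\in\cI_+}\frac{R_I}{\tau_I}U_I(x)^2
\quad\mbox{for all $x\in Z$}.
\end{equation}

Let $G=ug$. Lemma \ref{gauss} applies to $L_JG_J$ with
$\eta=1/d_{\min J}$. The children of $I$ have distinct minima, so
\[
(\bE U_I(G)^2)^{1/2}\le6\sum_{a\ge1}d_a^{-1}\le1 .
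\]
Since $\bE q(G)\le1$, \eqref{upper} and \eqref{sum} give $\ell(u)^2\le3$.

Now diagonalize $q\circ u$ in an orthonormal basis $(h_i)$ with
nonincreasing eigenvalues $q(uh_i)$, so that $q(uh_i)\le1/i$. Let $P_k$ be
the orthogonal projection onto $\Span\{h_i\mid d_{k-1}\le i<d_k\}$, and
let $\beta_k^2$ be the sum of the corresponding eigenvalues. Then
$\sum\beta_k^2\le1$. Let $h$ be in the range of $P_k$ and put $x=uh$. We
have
\begin{equation}\label{small}
|x|\le q(x)^{1/2}\le d_{k-1}^{-1/2}|h| .
\end{equation}
To estimate $U_I(x)$ we sort the children $J$ of $I$ into three groups.
\begin{itemize}
\item Those with $\min J\ge k$ contribute at most
$\sum_{a\ge k}d_a^{-4}|h|\le|h|/d_k$, by Lemma \ref{removal}.
\item At most one contains $k-1$, and it contributes at most $|x|$.
\item The others lie in $[1,k-2]$ and contribute at most
$\sum_{t\le k-2}|x_t|$.
\end{itemize}
These bounds do not depend on $I$. Hence \eqref{upper} and \eqref{sum}
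give
\begin{equation}\label{window}
\|uh\|\le3q(uh)^{1/2}+\frac{|h|}{d_k}+\sum_{t\le k-2}|(uh)_t|
\quad\mbox{for $h$ in the range of $P_k$}.
\end{equation}
Together with \eqref{small} this proves \eqref{blocks}.

Each term on the right of \eqref{window} is the norm of the image of $h$
under an operator into a Hilbert space. Therefore $\pi_2(uP_k)$ is at most
the sum of the Hilbert--Schmidt norms of these operators on the range of
$P_k$. There the operator $h\mapsto(uh)_t$ has rank at most $d_t$ and norm
at most $d_{k-1}^{-1/2}$. Consequently
\[
\pi_2(uP_k)\le3\beta_k+d_k^{-1/2}+\sum_{t\le k-2}(d_t/d_{k-1})^{1/2}
\le3\beta_k+k4^{1-k},
\]
and this sequence has $\ell_2$-norm at most 5.
\eproof

\noindent{\bf Proof of Theorem \ref{main}: }
(i) By Proposition \ref{key} and \eqref{dual},
$\ell(u)^2\le3\sum\|ue_i\|^2$ for every $u\colon\ell_2^N\to Z$. Thus $Z$
is of type 2. The rest is Proposition \ref{nothilbert}.

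(ii) Let $T$ be defined on $E\subseteq Z$. For $u\colon\ell_2^N\to E$,
Proposition \ref{key} and Lemma \ref{martingale} give
\[
\pi_2(Tu)\le(5\sqrt2+18)\,\mt(T)\,\pi_2(u^*)\le26\,\mt(T)\,\pi_2(u^*).
\]
Now apply Lemma \ref{criterion}.

(iii) If $Y$ is of cotype 2, this follows from (i) and Maurey's theorem
\cite{M}. If $Y$ is 2-uniformly smooth, every operator into $Y$ is of
martingale type 2, and (ii) applies. If $Y$ is a UMD space and $(\e_k)$
are independent random signs, then by (i)
\[
\bE\Big\|\sum_kT\Delta_k\Big\|^2
\le C_Y\,\bE\Big\|\sum_k\e_kT\Delta_k\Big\|^2
\le C'_Y\|T\|^2\sum_k\bE\|\Delta_k\|^2,
\]
and (ii) applies again.

(iv) We follow Zippin's argument for $\ell_p$ \cite{Z}; see also \cite{K}.
Give each $Z_m$ a 2-equivalent smooth norm and give $Z$ the corresponding
$\ell_2$-sum norm. Then $Z$ is smooth and reflexive. Its duality map $\cJ$
acts coordinatewise and is therefore weakly continuous on bounded sets.

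Let $E\subseteq Z$ be a closed subspace and let $f\in B_{E^*}$. Choose
$x\in E$ with $f(x)=\|f\|^2=\|x\|^2$. By smoothness, $\cJ x$ is the unique
norm preserving extension $\varphi(f)$ of $f$. Suppose that $f_\alpha\to
f$ weakly in $B_{E^*}$, and that the corresponding $x_\alpha$ converge
weakly along a subnet to $y\in E$. Along this subnet
$\varphi(f_\alpha)\to\cJ y$ weakly. Hence $\cJ y$ extends $f$, and since it
attains its norm on $E$, it equals $\varphi(f)$. By weak compactness,
$\varphi$ is weakly continuous. If $T\colon E\to C(K)$ has norm at most 1,
then $(\widetilde Tz)(k)=\varphi(T^*\delta_k)(z)$ defines an extension of
$T$.

The last assertion holds because $L_p(\mu)$ is of cotype 2 for $p\le2$,
is 2-uniformly smooth for $2\le p<\infty$, and is a $C(K)$-space for
$p=\infty$.
\eproof

\bremark
In (iii) one cannot replace 2-uniform smoothness by type 2. Indeed, by
\cite{LT} the space $Z$ has an uncomplemented subspace $Y$. It is of type
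2, and its identity does not extend. Also, by \cite[Corollary 2.10]{CN},
no space as in Theorem \ref{main} is isomorphic to a Banach lattice.
\eremark

\section{The spaces with $M_p$ for some $p$, $2<p<\infty$}

In this section we prove:

\begin{theorem}\label{char}
For a Banach space $X$ the following statements are equivalent:
\begin{itemize}
\item[(i)] $X$ has $M_p$ for some $p$, $2<p<\infty$.
\item[(ii)] There is a constant $C$ so that for all $N$ and all
$u\colon\ell_2^N\to X$
\[
\Big(\sum_na_n(u)^2\Big)^{1/2}\le C\pi_2(u^*).
\]
\item[(iii)] For every even integer $p$, every operator from a subspace of
$X$ to an $L_p$-space extends to an operator on $X$ which factors through
a Hilbert space.
\end{itemize}
Every space with these properties is a weak Hilbert space.
\end{theorem}

We may assume that $X$ is infinite dimensional. The first lemma uses the
spaces of Rosenthal \cite{R} as targets. This idea comes from
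\cite[Theorem 2.5]{CN}, where it is credited to Kalton and is applied to
unconditional sequences. Here we apply it to arbitrary functionals.

\begin{lemma}\label{bessel}
Let $X$ have $M_p$, $2<p<\infty$. There is a constant $C_0\ge1$ with the
following property. If $f_1,\dots,f_n\in B_{X^*}$ and
$F\colon X\to\ell_2^n$ is given by $Fx=(f_i(x))$, then there is an
$n\times n$ matrix $B$ with rows of Euclidean length at most $\frac14$ so
that $\|(1-B)F\|\le C_0$.
\end{lemma}

\bproof
For $0<\delta<1$ let $Y_\delta$ be $\bR^n$ with the norm
$\max(\|y\|_p,\delta|y|)$. These spaces are uniformly isomorphic to
uniformly complemented subspaces of $L_p$ (\cite{R},
\cite[Lemma 2.6]{CN}), and $X\oplus\ell_2$ has $M_p$ by
\cite[Theorem 1.5]{CN}. By the localization in \cite[Theorem 1.1]{CN}
there is thus a constant $M$, independent of $n$ and $\delta$, so that
every operator $T$ from a subspace of $(X\oplus\ell_2^n)_\infty$ to
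$Y_\delta$ has an extension of norm at most $M\|T\|$. We may assume
$M\ge1$.

Put $\delta=1/(4M)$ and define $\eta$ by $\eta^{1-2/p}=\delta$. On the
graph of $\eta F$ let $T(x,\eta Fx)=Fx\in Y_\delta$. Since
$\|Fx\|_p\le\|x\|^{1-2/p}|Fx|^{2/p}$, we have $\|T\|\le\eta^{-2/p}$. Write
an extension of norm at most $M\eta^{-2/p}$ in the form
$(x,h)\mapsto Ax+\eta^{-1}Bh$. Then $A=(1-B)F$ and
$|Ax|\le M\eta^{-1}\|x\|$. Also $\|B\colon\ell_2^n\to\ell_p^n\|\le
M\delta=\frac14$, which bounds the rows of $B$.
\eproof

\begin{lemma}\label{weakhilbert}
Each of the statements (i) and (ii) of Theorem \ref{char} implies that $X$
is a weak Hilbert space.
\end{lemma}

\bproof
We use (W1). Let $x_1,\dots,x_n\in B_X$, $f_1,\dots,f_n\in B_{X^*}$ and
$F=(f_i)\colon X\to\ell_2^n$.

Assume (i) and take $B$ from Lemma \ref{bessel}. Let $V$ be the span of
the eigenvectors of $(1-B)^*(1-B)$ with eigenvalues less than $\frac14$,
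and put $r=\dim V$. On $V$ we have $|Bh|\ge|h|/2$, while
$\|B\|_{\HS}^2\le n/16$. Hence $r\le n/4$. The component of $Fx_j$
orthogonal to $V$ has length at most $2|(1-B)Fx_j|\le2C_0$.

Compute $\det(Fx_1,\dots,Fx_n)$ in an orthonormal basis whose first $r$
vectors span $V$, and expand along the first $r$ rows. There are at most
$2^n$ terms. By the Cauchy--Binet formula each minor from the first $r$
rows is at most $2^nD_r(X)$ in absolute value, where $D_0(X)=1$. By
Hadamard's inequality each complementary minor is at most $(2C_0)^n$. Thus
\[
D_n(X)\le(8C_0)^n\max_{r\le n/4}D_r(X),
\]
and induction gives $D_n(X)\le(8C_0)^{2n}$.

Assume (ii) and define $u\colon\ell_2^n\to X$ by $ue_j=x_j$. Then
$\pi_2(u^*)\le\sqrt n$, so for each $k$ the operator $u$ has norm at most
$C\sqrt{n/k}$ on a subspace of codimension less than $k$. On this subspace
$Fu$ has Hilbert--Schmidt norm at most $Cn/\sqrt k$. It follows that
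$a_{2k-1}(Fu)\le Cn/k$, and hence
\[
|\det(Fu)|=\prod_{j\le n}a_j(Fu)\le\frac{(2Cn)^n}{n!}\le(2eC)^n .
\]
\eproof

For the implication (ii)$\Rightarrow$(iii) we need to know that a weak
Hilbert space behaves like a Hilbert space on operators of small norm.

\begin{lemma}\label{polynomial}
Let $X$ be a weak Hilbert space and let $\e>0$. There is a constant $C$ so
that for all $N$ and all $u\colon\ell_2^N\to X$
\begin{eqnarray}
\pi_2(u)&\le&C\big(\ell(u)+N^\e\|u\|\big),\label{poly1}\\
\pi_2(u)&\le&C\big(\pi_2(u^*)+N^\e\|u\|\big).\label{poly2}
\end{eqnarray}
\end{lemma}

\bproof
Let $r$ be a multiple of 8 with $40N^\e\le r\le48N^\e$. For a subisotropic
vector $\xi$ put $\xi'=r^{-1/2}\sum_{i\le r}g_i\xi_i$, where the $\xi_i$
are copies of $\xi$, the $g_i$ are standard Gaussian variables, and all
are independent. Then $\xi'$ is subisotropic. We claim that there is a
constant $c\in(0,1)$, depending only on $W$ from (W2), so that for
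$t\ge64\sqrt r\|u\|$
\begin{equation}\label{step}
\bP(\|u\xi\|\ge t)\ge\tfrac12\quad\Longrightarrow\quad
\bP(\|u\xi'\|\ge ct)\ge\tfrac12 .
\end{equation}

Define $v\colon\ell_2^r\to X$ by $ve_i=u\xi_i$. Let $f_i$ be a norming
functional for $u\xi_i$, chosen measurably as a function of $\xi_i$ alone.
Split the matrix $(f_i(u\xi_j))$ into its diagonal part $D\ge0$ and its
off-diagonal part $O$. By independence, $\bE\|O\|_{\HS}^2\le r^2\|u\|^2$.
The inequalities of Markov and Chebyshev show that with probability at
least $1-\frac1{16}-\frac4r\ge\frac34$ we have $\|O\|_{\HS}\le4r\|u\|$ and
at least $r/4$ entries of $D$ are $t$ or larger.

Fix such an outcome. Choose an orthogonal projection $P$ on $\ell_2^r$ of
corank less than $r/8$ with $\|vP\|=a_{r/8}(v)$. Then
\[
r\|vP\|\ge\sum_if_i(vPe_i)=\tr(DP)+\tr(OP)
\ge\frac{rt}8-4r^{3/2}\|u\|\ge\frac{rt}{16}.
\]
By (W2), $r^{-1/2}\ell(v)\ge t/(46W)$. With probability at least
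$\frac23$, the norm of a centered Gaussian vector is at least a universal
multiple of its $L_2$-norm (see e.g.\ \cite{LO}). Applying this to
$u\xi'=r^{-1/2}vg$, conditionally on the $\xi_i$, proves \eqref{step}.

To prove \eqref{poly1}, let $(h_i)$ be a Bessel family and scale $u$ so
that $\sum\|uh_i\|^2=1$. We must bound $\ell(u)+N^\e\|u\|$ from below. Let
$\xi$ be the random vector associated with the weights
$p_i=\frac23\|uh_i\|^2+\frac1{3N}|h_i|^2$. Then $|\xi|^2\le3N$,
$\|u\xi\|^2\le\frac32$ and $\bE\|u\xi\|^2=1$. In particular
$\bP(\|u\xi\|\ge\frac12)\ge\frac12$.

Put $j=\lceil2/\e\rceil$. If $64\sqrt r\|u\|>c^j/2$, we are done.
Otherwise we may apply \eqref{step} $j$ times, and the resulting vector
$\xi^{(j)}$ satisfies $\bE\|u\xi^{(j)}\|^2\ge c^{2j}/8$. It has the form
$\xi^{(j)}=\sum_lb_lg_l\xi_l$ with $r^j$ terms. Here the $g_l$ and $\xi_l$
are as before, and the family $(b_l)$ is independent of them. Each $b_l$
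is $r^{-j/2}$ times a product of $j-1$ independent standard Gaussian
variables. Hence
\[
\bE\sum_lb_l^2=1,\qquad\bE\sum_lb_l^4\le(3/r)^j\le\frac1{9N^2}.
\]
Given the $b_l$ and the $\xi_l$, the vector $\xi^{(j)}$ is Gaussian with
covariance $\Gamma=\sum b_l^2\,\xi_l\otimes\xi_l$. Centering the summands
and using the Hilbert--Schmidt norm, we get
\[
\bE\|\Gamma\|\le1+\Big(\bE|\xi|^4\;\bE\sum_lb_l^4\Big)^{1/2}\le2 .
\]
Therefore $c^{2j}/8\le\bE\,\ell(u\Gamma^{1/2})^2\le2\ell(u)^2$. This
proves \eqref{poly1}, and the same proof applies to $X^*$.

For \eqref{poly2} take $w\colon\ell_2^N\to X^*$ as in (W2), so that
$\|w\|\le\ell(w)\le1$. There is an orthogonal projection $P$ of corank at
most $N^\e$ with $\|wP\|\le WN^{-\e/2}$. By \eqref{poly1} for $X^*$ and
$\e/2$, the norm $\pi_2(wP)$ is bounded by a constant $C'$. Hence
\[
W^{-1}\ell(u)\le\tr(u^*wP)+\tr(u^*w(1-P))\le C'\pi_2(u^*)+N^\e\|u\| .
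\]
Inserting this in \eqref{poly1} gives \eqref{poly2}.
\eproof

\noindent{\bf Proof of Theorem \ref{char}: }
The implication (iii)$\Rightarrow$(i) is trivial, and the last assertion
is Lemma \ref{weakhilbert}.

(i)$\Rightarrow$(ii). Regard $u$ as an operator on $\ell_2$ which vanishes
on $(\ell_2^N)^\perp$. We choose orthonormal vectors $h_n$ and functionals
$f_n\in B_{X^*}$ by induction. Put
\begin{eqnarray*}
E_n&=&\Span\{uh_i\mid i<n\},\\
G_n&=&\{h\in\ell_2\mid\la h,h_i\ra=f_i(uh)=0\mbox{ for all $i<n$}\},\\
\alpha_n&=&\max\{{\rm dist}(uh,E_n)\mid h\in G_n,\ |h|=1\}.
\end{eqnarray*}
Let $h_n$ attain the maximum, and choose $f_n\in B_{X^*}$ which vanishes
on $E_n$ and satisfies $f_n(uh_n)=\alpha_n$. Then $f_i(uh_j)=0$ whenever
$i\ne j$.

Apply Lemma \ref{bessel} to $f_1,\dots,f_n$. For $i\le n$ the $i$th
coordinate of $(1-B)Fuh_i$ is $(1-B_{ii})\alpha_i\ge\frac34\alpha_i$. By
\eqref{dual}, and since $n$ is arbitrary,
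\begin{equation}\label{alpha}
\Big(\sum_i\alpha_i^2\Big)^{1/2}\le\tfrac43C_0\,\pi_2(u^*).
\end{equation}
By Lemma \ref{weakhilbert} we may use (W3). Let $S$ be the operator it
gives for $E_n$, and let $Q$ be the orthogonal projection onto $G_n$. Then
$\|(1-S)uQ\|\le(K+1)\alpha_n$, and $u-(1-S)uQ$ has rank at most
$(K+2)(n-1)$. Hence
\[
a_{(K+2)(n-1)+1}(u)\le(K+1)\alpha_n\quad\mbox{for all $n\ge1$},
\]
and (ii) follows from \eqref{alpha}.

(ii)$\Rightarrow$(iii). Let $E\subseteq X$, let $T\colon E\to L_p(\mu)$
have norm 1, and let $u\colon\ell_2^N\to E$ satisfy $\sum a_n(u)^2\le1$.
By (ii) and Lemma \ref{criterion} it suffices to bound $\pi_2(Tu)$ by a
constant depending only on $X$ and $p$.

For $k\ge0$ choose a subspace $G_k\subseteq\ell_2^N$ of codimension less
than $2^k$ on which $u$ has norm $a_{2^k}(u)$. The codimension of
$G_0\cap\dots\cap G_k$ is at most $2^{k+1}-2$. We can therefore choose an
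orthonormal basis $(h_i)$ with $h_i\in G_k$ whenever $i\ge2^{k+1}-1$. Let
$\rho_i$ be the norm of $u$ on $\Span\{h_l\mid l\ge i\}$. Then
$\rho_i\le a_{\lceil i/4\rceil}(u)$, so
\[
\sum_i\rho_i^2\le4,\qquad\rho_i\le2/\sqrt i .
\]
Put $N_{-1}=0$ and $N_j=2^{p^j}$ for $j\ge0$. Let $u_j$ be $u$ composed
with the orthogonal projection onto $\Span\{h_i\mid N_{j-1}<i\le N_j\}$.
Then $\pi_2(u_0)\le\sqrt2$, and $\|u_j\|\le2N_{j-1}^{-1/2}$ for $j\ge1$.
By Lemma \ref{weakhilbert} we may apply \eqref{poly2} on this span with
$\e=1/(4p)$. In view of \eqref{dual} this gives, for $j\ge1$,
\[
\pi_2(u_j)\le C\Big(\Big(\sum_{N_{j-1}<i\le N_j}\rho_i^2\Big)^{1/2}
+2N_{j-1}^{-1/4}\Big).
\]
Thus $\sum\pi_2(u_j)^2$ is bounded by a constant.

Finally apply Lemma \ref{even} separately to the operators $Tu_j$ with $j$
even and to those with $j$ odd. For $j\ge2$ the ranges of the predecessors
of $Tu_j$ span a space of dimension at most $N_{j-2}$, and
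\[
\sum_{j\ge2}N_{j-2}^{(p-1)/2}\|Tu_j\|\le2\sum_{j\ge2}N_{j-2}^{-1/2}<\infty .
\]
This gives the required bound for $\pi_2(Tu)$.
\eproof

Theorem \ref{main} shows that the properties $M_p$ do not characterize
Hilbert spaces. They do so when they are also required of the dual:

\begin{corollary}\label{both}
Let $2<p,q<\infty$. A Banach space $X$ is isomorphic to a Hilbert space if
and only if $X$ has $M_p$ and $X^*$ has $M_q$.
\end{corollary}

\bproof
Only the sufficiency needs proof. By Theorem \ref{char} both $X$ and $X^*$
satisfy (ii), say with constant $C$. For $u\colon\ell_2^N\to X$ and
$v\colon X\to\ell_2^N$ we have $a_{2n-1}(u^*v^*)\le a_n(u)a_n(v^*)$ and
$\pi_2(v^{**})=\pi_2(v)$. Hence
\[
|\tr(vu)|\le2\sum_na_n(u)a_n(v^*)\le2C^2\pi_2(u^*)\pi_2(v).
\]
Since $\pi_2$ is in trace duality with itself, $\pi_2(u)\le2C^2\pi_2(u^*)$.
By Lemma \ref{criterion} the identity of $X$ factors through a Hilbert
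space.
\eproof

In particular $Z$ is a weak Hilbert space with all the properties $M_p$,
while its dual fails $M_p$ for every $p$, $2<p<\infty$.

\end{document}
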